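\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\lra}[1]{\langle #1\rangle}

\title[Nonlinear metastability of non-parallel vortices]{Nonlinear metastability of non-parallel vortices via inviscid damping and enhanced dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 2D Navier--Stokes equations with small viscosity $\nu$ near a stable vortex in a smooth bounded domain. The vortex need not be circular. Under a twist condition and a spectral condition, we prove that a vorticity perturbation of size $\ve$ in $L^2$ follows a streamline-averaged diffusion equation up to the viscous time, with relative mean-square error $O(\nu^{1/2}+\ve^{2/3})$. No relation between $\ve$ and $\nu$ is required. For $\ve\le\nu^{3/4}$, enhanced dissipation holds at the optimal linear rate. The result applies to even perturbations of the unforced principal mode of a slightly eccentric ellipse, and to arbitrary perturbations of a family of vortices in rounded triangles.
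\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Planar flows at high Reynolds number are observed to settle quickly near steady solutions of the Euler equations, and then to evolve on the viscous time scale $\nu^{-1}$. Beck and Wayne \cite{BW} and Lin and Xu \cite{LX} studied this metastability for the Kolmogorov flow. In general the question reads as follows.

\smallskip
{\it Given a stable steady Euler flow, how large can a perturbation be if its unsteady part is to disappear in a time $o(\nu^{-1})$, and which equation governs the remaining part?}
\smallskip

The known nonlinear answers concern flows with a continuous symmetry.
\begin{itemize}
\item For parallel flows, see \cite{BMV} (Couette), \cite{LX,WZZ2,CJWZ} (Kolmogorov) and \cite{CEW,XC} (Poiseuille). Chen, Li, Shen and Zhang \cite{CLSZ} treat symmetric convex flows in a no-slip channel, for perturbations of size $\nu^{2/3}$.
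\item For the Lamb--Oseen vortex, see Gallay \cite{Ga}, who builds on \cite{LWZ}. The linear inviscid theory of radial vortices is developed in \cite{BCV}.
\end{itemize}
Without such a symmetry the linearized equation no longer splits into ordinary differential equations, and the background diffusion no longer preserves the streamlines. The closest results are linear.
\begin{itemize}
\item Lin and Zeng \cite[Theorem 11.7]{LZ} prove a weak form of damping for the linearized Euler equation at general steady flows. Lin and Xu \cite{LX} do so for the dipole on the square torus, and point out the difficulty of the viscous problem for non-parallel flows.
\item The unstable spectrum of the Taylor--Green vortex is determined in \cite{CCDV}. Dahne and Jia \cite{DJ} study the linearized Euler dynamics at the symmetric dipole.
\item For passive scalars, averaging along closed streamlines goes back to Rhines and Young \cite{RY}. Quantitative results are in \cite{BCM,DJS}.
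\end{itemize}
We are not aware of a quantitative nonlinear result of this kind for a vortex that is not radial. The goal of this paper is to prove one, for perturbations whose size is independent of $\nu$.

Let $D\subset\R^2$ be smooth, bounded and simply connected, with first Dirichlet eigenvalue $\mu$. To a vorticity $\om$ we associate $\psi$ and $u$ by $-\Delta\psi=\om$, $\psi|_{\pa D}=0$ and $u=(\pa_2\psi,-\pa_1\psi)$. A \emph{vortex} is a smooth solution of
\[
-\Delta\psi_*=\om_*=F(\psi_*),\qquad \psi_*|_{\pa D}=0,
\]
with $F$ smooth, whose only critical point in $\overline D$ is a nondegenerate maximum $x_0\in D$. We label each streamline by the fraction $s\in[0,1]$ of the area that it encloses, and write $2\pi/\Omega(s)$ for its period. Let $P$ be the time average along streamlines, and put
\[
f=F'(\psi_*),\qquad L\om=u_*\cdot\nabla(\om-f\psi).
\]
Perturbations are taken in $X=L^2(D)$. If $D$ and $\psi_*$ are invariant under $x\mapsto-x$, we may instead take for $X$ the even functions.

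A \emph{neutral mode} is a nonzero $\om\in H^{-1}(D)$, in the symmetry class of $X$, such that $P\om=0$, $|x-x_0|\om\in L^2$, and $L\om=i\la\om$ in $D\setminus\{x_0\}$ for some $\la\in\R$. We make three assumptions.
\begin{itemize}
\item[(H1)] $\Omega'\neq0$ on $[0,1]$, and $f(x_0)\Omega'(0)<0$.
\item[(H2)] Either (I) one of Arnold's conditions \cite{Ar}, $f<0$ or $0<f<\mu$, holds on $\overline D$, or (II) $F(\psi)=\mu\psi$.
\item[(H3)] There is no neutral mode.
\end{itemize}

We consider the Navier--Stokes equation for a vorticity $W$ with velocity $U$. In case (I), a force keeps the vortex steady:
\[
\pa_tW+U\cdot\nabla W=\nu\Delta(W-\om_*),\qquad W|_{\pa D}=\om_*.
\]
In case (II) there is no force, and the boundary is free:
\[
\pa_tW+U\cdot\nabla W=\nu\Delta W,\qquad W|_{\pa D}=0 .
\]
Set $\tau=\nu t$, with $(\alpha,\beta)=(1,0)$ in case (I) and $(\alpha,\beta)=(e^{-\mu\tau},\mu)$ in case (II). Writing $W=\alpha(\om_*+\om)$, both problems become
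\begin{equation}\label{NS}
\pa_\tau\om+\nu^{-1}\alpha\,(L\om+u\cdot\nabla\om)=\Delta\om+\beta\om,\qquad \om|_{\pa D}=0,\qquad \om(0)=\om^{\rm in}.
\end{equation}
For $\om^{\rm in}\in X$ the solution is classically known to be global, unique, and smooth for $\tau>0$.

\subsection{Main results}
By Lemma \ref{lem:proj}, each $\om$ has a unique decomposition
\[
\om=\om^\flat+\om^\sharp,\qquad L\om^\flat=0,\qquad P\om^\sharp=0 .
\]
We call $\om^\flat$ the slow part and $\om^\sharp$ the fast part, and denote their velocities by $u^\flat$ and $u^\sharp$. The averaged equation is the linear parabolic problem
\begin{equation}\label{AV}
L\om^{\rm av}=0,\quad \pa_\tau P\om^{\rm av}=P(\Delta+\beta)\om^{\rm av},\quad \om^{\rm av}|_{\pa D}=0,\quad P\om^{\rm av}(0)=P\om^{\rm in}.
\end{equation}
It does not contain $\nu$. Throughout, $\n\cdot$ is the $L^2$ norm.

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H3)} and let $T>0$. There exist $\ve_0,C>0$ with the following property. Let $0<\nu\le1$ and $\om^{\rm in}\in X$ with $\ve:=\n{\om^{\rm in}}\le\ve_0$, and put
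\[
\kappa=\nu^{1/2}+\ve^{2/3}.
\]
Then the solution of \eqref{NS} satisfies
\begin{align}
\int_0^T\n{u^\sharp}^2\,d\tau&\le C\kappa^2\ve^2,\label{ID}\\
\int_0^T\n{\om-\om^{\rm av}}^2\,d\tau&\le C\kappa\,\ve^2.\label{ED}
\end{align}
If $P\om^{\rm in}=0$, then also
\begin{equation}\label{PT}
\n{\om(\tau)}^2\le C\kappa\,\tau^{-1}\ve^2,\qquad 0<\tau\le T.
\end{equation}
\end{theorem}

The next theorem has no spectral assumption.

\begin{theorem}\label{thm:ex}
The conclusions of Theorem \ref{thm:main} hold in the following cases.
\begin{itemize}
\item[(a)] $D=D_\delta$ belongs to a smooth family of centrally symmetric domains, $D_0$ is a disk, and $|\delta|$ is small. The function $\psi_*$ is a positive first Dirichlet eigenfunction, and $X$ consists of the even functions.
\item[(b)] $D$ is the component containing $0$ of $\{\frac14r^2-\frac16r^3\cos3\theta<h\}$, with any $0<h<\frac1{12}$. Here $F(\psi)=1+\delta\psi$, with $\delta>0$ small depending on $h$, and $X=L^2(D)$.
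\end{itemize}
\end{theorem}

Some comments are in order.
\begin{itemize}
\item The constant $\ve_0$ is independent of $\nu$. In the original time variable, \eqref{PT} says that relaxation takes a time $O(\nu^{-1/2}+\ve^{2/3}\nu^{-1})$. This is $o(\nu^{-1})$ whenever $\ve,\nu\to0$, at any relative speed.
\item For $\ve\le\nu^{3/4}$ we obtain
\[
\int_0^{T/\nu}\Big(\n{u^\sharp}^2+\nu^{1/2}\n{\om-\om^{\rm av}}^2\Big)dt\lesssim\ve^2 .
\]
The power $\nu^{1/2}$ is optimal (Appendix \ref{app:opt}). We do not know whether the term $\ve^{2/3}$ is optimal.
\item Case (a) is unforced and includes ellipses of small eccentricity. The domains in (b) exhaust an equilateral triangle as $h\uparrow\frac1{12}$, so these vortices are far from radial.
\item A spectral assumption is needed. If $L$ has an eigenfunction in $X$ with eigenvalue $i\la\ne0$, the linearized Euler equation has a periodic solution, and \eqref{ID} fails in the limit $\ve\ll\nu\to0$. This happens in the disk for odd perturbations (Section \ref{sec:ex}).
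\item No-slip walls and flows with hyperbolic points, such as the dipole, are not covered.
\end{itemize}

\subsection{Key ideas and outline of the proof}
Our starting point is the method of \cite{CLSZ}. There the velocity is bounded by $\nu^{-1/2}$ times the $H^{-1}$ norm of the source in the Orr--Sommerfeld equation, and Plancherel's theorem turns this into space-time estimates. Three of its ingredients are a bound for the stream function at the critical layer, obtained by testing against a bump, Hardy inequalities, and a coercive identity for the Rayleigh equation. We use all three.
\begin{itemize}
\item {\bf A resolvent estimate without viscosity.} We prove that if $P\om=0$ and $(L-i\la)\om=g_1+g_2$, then
\[
\n{\om}_{H^{-1}}\lesssim\ell^2\n{\om}_{H^1}+\ell^{-2}\n{g_1}_{H^{-1}}+\ell^{-1}\n{g_2}\qquad\text{for every }\ell>0 .
\]
The choice $\ell=\nu^{1/4}$ gives the scaling of \cite{CLSZ}. Since $\ell$ is free, the viscous and the nonlinear terms can both be treated as sources, with $\ell^2=\kappa$.
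\item {\bf Critical layers without separation of variables.} In action-angle variables the transport is diagonal, while the Laplacian couples all angular modes. We estimate each critical layer separately, and handle the coupling by compactness, in the spirit of \cite{WZZ1}. Concentration at $x_0$ is excluded by a Pohozaev identity.
\item {\bf Casimirs as test functions.} The equation for $P\om$ contains the term $\nu^{-1}P(u\cdot\nabla\om)$, which has no direct bound uniform in $\nu$. We replace linear test functions by Casimirs, which the transport conserves exactly. The quadratic correction is a wave activity in the sense of \cite{MS}.
\end{itemize}
Section \ref{sec:red} fixes the coordinates, and Section \ref{sec:res} proves the resolvent estimate. Sections \ref{sec:fast} and \ref{sec:slow} treat the fast and slow parts. Section \ref{sec:ex} proves Theorem \ref{thm:ex}.

\section{Reduction to the disk}\label{sec:red}

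By Lemma \ref{lem:AA}, there is a smooth diffeomorphism $\Phi$ from the closed unit disk onto $\overline D$, with constant Jacobian, such that $s=|y|^2$ at $x=\Phi(y)$. We identify functions through $\Phi$, and let $\theta$ be the polar angle of $y$. Then $P$ is the mean in $\theta$, $f=f(s)$, and
\begin{equation}\label{Ldisk}
-\Delta=\A:=-\operatorname{div}_y(a\nabla_y),\qquad L=\Omega(s)\,\pa_\theta\,(1-f\A^{-1}),
\end{equation}
where $a$ is a smooth positive definite matrix and $\Omega>0$. The projection $P$ is bounded on $H^{-1}$, $L^2$, $H^1_0$ and $H^2$. In the even case, $x\mapsto-x$ is the shift by half a period on each streamline, that is, $y\mapsto-y$. Functions of $s$ will be called radial.

\begin{lemma}\label{lem:proj}
Assume {\rm(H2)}. For each radial $m\in H^{-1}$ there is a unique $Sm$ with $PSm=0$ and $L(m+Sm)=0$. The operator $S$ is bounded from $H^{-1}$ to $H^1_0$ and from $L^2$ to $H^2$.
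\end{lemma}

\begin{proof}
The equation for $z=Sm$ is $z=f(1-P)\A^{-1}(m+z)$. It is a Fredholm equation on $\{z\in L^2:Pz=0\}$. A solution with $m=0$ satisfies $\int|z|^2/f=\lra{\A^{-1}z,z}$. In case (I) this forces $z=0$. In case (II) it forces $z$ to be a multiple of $\psi_*$, and then $Pz=0$ gives $z=0$. The bounds follow from elliptic regularity.
\end{proof}

Thus $\om^\flat=P\om+SP\om$. The map $Q:\om\mapsto\om^\sharp$ is bounded on $H^{-1}$, $L^2$ and $H_0^1$, and $QL=LQ=L$.

On radial functions, $P\A$ acts as $\A_0=-\operatorname{div}_y(\bar a\nabla_y)$, where $\bar a=P(ay\cdot y)/|y|^2$ is smooth and positive. The operator $R=P\A S$ is bounded on $L^2$. Hence \eqref{AV} reads
\begin{equation}\label{AV2}
\om^{\rm av}=m^{\rm av}+Sm^{\rm av},\qquad \pa_\tau m^{\rm av}+\A_0m^{\rm av}+(R-\beta)m^{\rm av}=0,
\end{equation}
with Dirichlet condition. It is well posed, and $\n{m^{\rm av}}_{L^2(0,T;H^1)}\lesssim\ve$.

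\section{Resolvent estimates for the Rayleigh operator}\label{sec:res}

Call a smooth triple $(a,\Omega,f)$ \emph{admissible} if $a$ is positive definite, $\Omega>0$, $\Omega'\ne0$ and $f(0)\Omega'(0)\le0$. It defines $L$ through \eqref{Ldisk}. In the even case, $a$ is required to be even.

\begin{proposition}\label{prop:key}
Let an admissible triple have no neutral mode. There is $C$ such that the following holds for all triples in a $C^2$ neighborhood of it. If $\la\in\R$, $\ell>0$, $\om\in H^1_0\cap X$, $P\om=0$ and $(L-i\la)\om=g_1+g_2$, then
\begin{equation}\label{key}
\n{\om}_{H^{-1}}\le C\big(\ell^2\n{\om}_{H^1}+\ell^{-2}\n{g_1}_{H^{-1}}+\ell^{-1}\n{g_2}\big).
\end{equation}
\end{proposition}

\subsection{Critical layer estimates}
For an integer $k\neq0$, let $H_k$ be the completion of $C_c^\infty(0,1)$ for the norm
\[
|\vp|_k^2=\int\big(s|\vp'|^2+k^2s^{-1}|\vp|^2\big)\,ds ,
\]
and let $|\cdot|_{k,*}$ be the dual norm. Elements of $H_k$ are extended by zero to $s>1$. If $\om=\sum_{k\ne0}\om_k(s)e^{ik\theta}$, then $\n\om_{H^1}^2\sim\sum|\om_k|_k^2$ and $\n\om_{H^{-1}}^2\sim\sum|\om_k|_{k,*}^2$. The norm $|\cdot|_k$ is invariant under dilations of $s$, and
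\begin{equation}\label{basic}
\n\vp_{L^\infty}\le|k|^{-1/2}|\vp|_k,\qquad |\vp(s)-\vp(s')|\le|\log(s/s')|^{1/2}|\vp|_k .
\end{equation}
Hardy's inequality near $\si$, together with $|s-\si|\ge s/3$ elsewhere, gives
\begin{equation}\label{hardy}
\int\frac{s|\vp|^2}{(s-\si)^2}\,ds\lesssim|\vp|_k^2\qquad\text{if }\si\le0,\text{ or if }\si>0\text{ and }\vp(\si)=0 .
\end{equation}

Fix a smooth even function $\chi$ with values in $[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For $\si\in\R$ and $\ell>0$, define
\[
\si_+=\max(\si,\ell^2),\qquad d=(\ell^4\si_+)^{1/3},\qquad Z(s)=\frac{\chi((s-\si)/d)}{s-\si}.
\]
Note that $\ell^2\le d\le\si_+$. Put $\rho=(d/\si)^{1/2}=(\ell^2/\si)^{1/3}$ if $\si>\ell^2$, and $\rho=0$ otherwise.

\begin{lemma}\label{lem:layer}
Let $w,p\in H_k$ satisfy $(s-\si)w=p+e_1+e_2$ on $(0,1)$, and set
\[
\eta=\ell^2|w|_k+|k|\ell^{-2}|e_1|_{k,*}+\ell^{-1}\n{e_2}_{L^2}.
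\]
Then, with absolute constants,
\begin{align}
|Zp|_{k,*}&\lesssim|k|^{-1/2}|p|_k,\label{La}\\
|w-Zp|_{k,*}&\lesssim\eta+|k|^{-1/2}\rho\,|p|_k,\label{Lb}\\
|p(\si)|&\lesssim\eta+\rho\,|p|_k\qquad\text{if }\si>\ell^2.\label{Lc}
\end{align}
\end{lemma}

\begin{proof}
Let $\vp\in H_k$, $\si>0$ and $0<\delta\le\frac12$. Since $Z$ is odd about $\si$, we may subtract $(p\bar\vp)(\si)$ from $p\bar\vp$ in the following integral. By \eqref{basic},
\begin{equation}\label{pv}
\Big|\int_{|s-\si|<\delta\si}Zp\bar\vp\,ds\Big|\lesssim\delta^{1/2}|k|^{-1/2}|p|_k|\vp|_k .
\end{equation}
For $|s-\si|\ge\si/2$, and for all $s$ if $\si\le0$, we have $|Z|\le3/s$. This proves \eqref{La}.

Next, write
\[
w-Zp=Z(e_1+e_2)+\big(1-\chi((s-\si)/d)\big)w .
\]
Since $s\le\si_++|s-\si|$, we have
\[
\n Z_{L^\infty}\le\ell^{-2},\qquad \n Z_{L^2}\lesssim\ell^{-1},\qquad\int_0^1s|Z'|^2ds\lesssim\si_+d^{-3}+d^{-2}\lesssim\ell^{-4}.
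\]
Hence $|Z\vp|_k\lesssim\ell^{-2}|\vp|_k$, and $|Z(e_1+e_2)|_{k,*}\lesssim\eta$. Let $I=[\si-2d,\si+2d]$. By \eqref{basic}, it remains to prove \eqref{Lc} and
\begin{equation}\label{supw}
d\sup_{I\cap(0,1)}|w|\lesssim\eta+\rho|p|_k .
\end{equation}

{\it Case 1: $\si<10d$.} Then $d\lesssim\ell^2$, and $\rho\gtrsim1$ if $\si>\ell^2$. Both bounds follow from \eqref{basic}.

{\it Case 2: $\si\ge10d$.} Then $d\rho=\ell^2$, and the oscillation of any $\vp\in H_k$ on $I$ is $O(\rho|\vp|_k)$. If $\si+2d\ge1$, both $w$ and $p$ vanish somewhere in $I$, and we are done.

Otherwise, let $\zeta$ be a smooth even function of integral one supported in $[-1,1]$, and put $\zeta_j=d^{-1}\zeta((s-\si)/d-j)$ for $j=0,1$. Then
\[
\int(s-\si)\zeta_j\,ds=jd,\qquad|\zeta_j|_k\lesssim|k|\ell^{-2},\qquad\n{\zeta_j}_{L^2}\lesssim\ell^{-1}.
\]
Testing the equation against $\zeta_j$ gives $|jd\,w(\si)-p(\si)|\lesssim\eta+\rho|p|_k$. The choice $j=0$ yields \eqref{Lc}, and then $j=1$ yields \eqref{supw}.
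\end{proof}

\begin{lemma}\label{lem:lim}
Fix $k\neq0$. Let $Z_n=\chi((s-\si_n)/d_n)/(s-\si_n)$, with $\si_n\to\si\in(0,\infty)$ and $d_n\to0$. Suppose that $p_n\rightharpoonup p$ and $\vp_n\rightharpoonup\vp$ weakly for the norm $|\cdot|_k$ on $(0,\infty)$, and that $p(\si)=0$. Then for $\si<A<\infty$,
\[
\int_0^AZ_np_n\bar\vp_n\,ds\to\int_0^A\frac{p\bar\vp}{s-\si}\,ds .
\]
\end{lemma}

\begin{proof}
By \eqref{basic}, $p_n$ and $\vp_n$ are uniformly bounded and converge pointwise. As in \eqref{pv}, the set $|s-\si_n|<\delta\si_n$ contributes $O(\delta^{1/2})$. On its complement we use dominated convergence. Finally let $\delta\to0$; the limit integrand is integrable because $p(\si)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Suppose that the proposition fails. Then there are triples $(a_n,\Omega_n,f_n)\to(a,\Omega,f)$ in $C^2$, and $\la_n,\ell_n,\om_n,g_{1,n},g_{2,n}$, such that $\n{\om_n}_{H^{-1}}=1$ and the bracket in \eqref{key} tends to zero. Since $\n{\om_n}_{H^1}\gtrsim1$, we have $\ell_n\to0$.

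We pass to subsequences freely. Thus $\psi_n=\A_n^{-1}\om_n\rightharpoonup\psi$ in $H^1_0$, $\om_n\rightharpoonup\om=\A\psi$ in $H^{-1}$, and $\la_n\to\la\in[-\infty,\infty]$.

{\bf Step 1. High modes.}
Extend $\Omega_n$ to a convergent sequence of diffeomorphisms of $\R$, with $|\Omega_n'|\sim1$ and $|\Omega_n''|\lesssim1$. For $k\ne0$, define $\si_{n,k}$ by $\Omega_n(\si_{n,k})=\la_n/k$, and write
\[
\Omega_n(s)-\la_n/k=(s-\si_{n,k})\,b_{n,k}(s).
\]
Then $|b_{n,k}|\sim1$ and $|b_{n,k}'|\lesssim1$. The $k$-th mode of the equation is
\[
(s-\si_{n,k})\om_{n,k}=p_{n,k}+\frac{(g_{1,n}+g_{2,n})_k}{ik\,b_{n,k}},\qquad p_{n,k}=q_{n,k}\psi_{n,k},\qquad q_{n,k}=\frac{f_n\Omega_n}{b_{n,k}} .
\]
Lemma \ref{lem:layer} applies, with $\sum_k\eta_{n,k}^2\to0$ and $\sum_k|p_{n,k}|_k^2\lesssim1$. By \eqref{La} and \eqref{Lb},
\begin{equation}\label{tail}
\sum_{|k|>K}|\om_{n,k}|_{k,*}^2\lesssim o(1)+K^{-1}.
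\end{equation}

{\bf Step 2. The weak limit vanishes.}
For each $k$ we have $\si_{n,k}\to\si_k\in[-\infty,\infty]$. If $\la$ is infinite, so is every $\si_k$. Then $Z_{n,k}\to0$ uniformly on $(0,1)$, and \eqref{Lb} and \eqref{tail} give $\om_n\to0$ in $H^{-1}$, which is impossible. So $\la$ is finite, and $q_{n,k}\to q_k$ uniformly.

Let $\si_k\ne0$. Then $\rho_{n,k}\to0$. If $\si_k>0$, \eqref{Lc} gives $(q_k\psi_k)(\si_k)=0$. By \eqref{Lb}, together with Lemma \ref{lem:lim} if $\si_k>0$ and uniform convergence of $Z_{n,k}$ if $\si_k<0$, we get
\begin{equation}\label{limit}
\om_{n,k}\to\om_k=\frac{q_k\psi_k}{s-\si_k}.
\end{equation}
This convergence holds against every weakly convergent sequence of test functions, so it is strong for $|\cdot|_{k,*}$.

The equality $\si_k=0$ means $\la=k\Omega(0)$. It holds for at most one index $k_0$, which we drop from the notation $\si_n,\rho_n,Z_n,q_n$. After multiplying $\ell_n$ by a constant, one of two alternatives holds:
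\[
\text{(i) }\si_n\le\ell_n^2\text{ for all }n,\qquad\qquad\text{(ii) }\si_n/\ell_n^2\to\infty .
\]
In both cases $\rho_n\to0$. Hence \eqref{limit} holds for $k_0$ in the sense of distributions on $(0,1)$.

It follows that $L\om=i\la\om$ away from the origin. Moreover $P\om=0$, and $|y|\om\in L^2$ by \eqref{hardy}. As there is no neutral mode, $\om=0$ and $\psi=0$. In view of \eqref{tail}, the index $k_0$ must exist, and
\begin{equation}\label{onemode}
\om_n-Z_nq_n\psi_{n,k_0}e^{ik_0\theta}\to0\qquad\text{in }H^{-1}.
\end{equation}

{\bf Step 3. No concentration at the center.}
Testing \eqref{onemode} against $\psi_n$, we obtain
\begin{equation}\label{energy}
1\lesssim\int_0^1Z_nq_n|\psi_{n,k_0}|^2\,ds+o(1).
\end{equation}
The uniform limit $q$ of $q_n$ satisfies $q(0)=f(0)\Omega(0)/\Omega'(0)\le0$.

We have $0\le Z_n\le2/s$ on all of $(0,1)$ in case (i), and on $s\ge2\si_n$ in case (ii). Split this region at a small $s_0$. The part $s>s_0$ contributes $o(1)$, because $\psi_n\rightharpoonup0$. The part $s<s_0$ contributes at most $C\sup_{s<s_0}\max(q_n,0)$, which is small with $s_0$. So the contribution of this region has a nonpositive upper limit. In case (i) this contradicts \eqref{energy}.

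In case (ii) it remains to treat $s<2\si_n$. Set $\Psi_n(y)=\psi_n(\sqrt{\si_n}\,y)$, extended by zero. Modulo constants, $\Psi_n$ converges weakly to some $\Psi$ with $\nabla\Psi\in L^2(\R^2)$. By \eqref{Lc}, $q(0)\Psi_{k_0}(1)=0$. The rescaled multiplier $\si_nZ_n(\si_ns)$ has the form required in Lemma \ref{lem:lim}, with center $1$ and width $\rho_n^2$. Testing \eqref{onemode} against rescaled test functions therefore gives
\[
-\operatorname{div}(a(0)\nabla\Psi)=V:=\frac{q(0)\Psi_{k_0}(s)}{s-1}\,e^{ik_0\theta}\qquad\text{in }\R^2 .
\]
By \eqref{hardy}, $(1+|y|)V\in L^2$.

Multiply this equation by $y\cdot\nabla\overline\Psi$, cut off at a radius tending to infinity. In two dimensions the Dirichlet integral is dilation invariant, so $\operatorname{Re}\int V\,y\cdot\nabla\overline\Psi\,dy=0$. That is,
\[
0=q(0)\int_0^\infty\frac{s}{s-1}\,\pa_s|\Psi_{k_0}|^2\,ds=q(0)\int_0^\infty\frac{|\Psi_{k_0}|^2}{(s-1)^2}\,ds .
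\]
Thus $q(0)\Psi_{k_0}=0$. By Lemma \ref{lem:lim}, the region $s<2\si_n$ contributes $o(1)$ to \eqref{energy}, and we again have a contradiction. \qed

\section{Nonlinear inviscid damping and enhanced dissipation}\label{sec:fast}

From now on, implicit constants depend only on the vortex and on $T$. Hypothesis (H3) is used only through \eqref{key}.

\subsection{Energy estimates}
We use Arnold's functional. For its use in the presence of viscosity, see \cite{GS}.

\begin{lemma}\label{lem:en}
If $\ve$ is small, then for $0\le\tau_1\le\tau_2\le T+1$,
\[
\n{\om(\tau_2)}^2+\int_{\tau_1}^{\tau_2}\n{\nabla\om}^2d\tau\lesssim\n{\om(\tau_1)}^2 .
\]
The same holds if $\alpha$ is replaced by $-\alpha$ in \eqref{NS}.
\end{lemma}

\begin{proof}
The sign of the transport term plays no role below.

{\it Case} (I). Let $G=F^{-1}$ on the range of $\om_*$, and extend $G'$ by constants. Let $N'=G$ and
\[
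\mathcal E=\int_D\big(N(\om_*+\om)-N(\om_*)-G(\om_*)\om\big)-\tfrac12\n{\nabla\psi}^2 .
\]
Since $G(\om_*)=\psi_*$, the functional $\mathcal E$ equals a Casimir minus the kinetic energy, up to a constant. By (H2), $(\operatorname{sgn}f)\,\mathcal E\sim\n\om^2$. Only the viscous term changes $\mathcal E$:
\[
\frac{d\mathcal E}{d\tau}=-\int G'(\om_*+\om)|\nabla\om|^2-\int\big(G'(\om_*+\om)-G'(\om_*)\big)\nabla\om_*\cdot\nabla\om+\n\om^2 .
\]
Hence $(\operatorname{sgn}f)\,\mathcal E'\le-c\n{\nabla\om}^2+C\n\om^2$, and Gronwall's lemma applies.

{\it Case} (II). Write $\om=\gamma\om_*+\tilde\om$ with $\tilde\om\perp\om_*$. The form $E(\om)=\n\om^2-\mu\n{\nabla\psi}^2$ satisfies $E(W)=\alpha^2E(\om)\sim\n{\tilde\om}^2$. The energy and enstrophy identities give
\[
\frac{d}{d\tau}E(W)=-2\big(\n{\nabla W}^2-\mu\n W^2\big)\le-c\n{\nabla\tilde\om}^2 .
\]
This proves the estimate for $\tilde\om$. The energy identity also gives
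\[
\frac d{d\tau}\Big((1+\gamma)^2\n{\nabla\psi_*}^2+\n{\nabla\tilde\psi}^2\Big)=-2E(\om).
\]
By continuity, $1+\gamma$ stays close to $1$, and $|\gamma(\tau_2)-\gamma(\tau_1)|\lesssim\n{\om(\tau_1)}^2$.
\end{proof}

\subsection{Space-time estimates for the fast part}

\begin{proposition}\label{prop:fast}
We have $\n{\om^\sharp}_{L^2(0,T;H^{-1})}\lesssim\kappa\ve$ and $\n{\om^\sharp}_{L^2(0,T;L^2)}\lesssim\kappa^{1/2}\ve$.
\end{proposition}

\begin{proof}
For $\tau<0$, define $\om(\tau)$ as the value at time $|\tau|$ of the solution of \eqref{NS} with $\alpha$ replaced by $-\alpha$, and with the same data. Extend $\alpha$ evenly. On $|\tau|\le T+1$, the function $\om$ is continuous in $L^2$ and solves
\[
\pa_\tau\om+\nu^{-1}\alpha(L\om+u\cdot\nabla\om)=\operatorname{sgn}(\tau)(\Delta+\beta)\om .
\]
By Lemma \ref{lem:en}, $\n\om_{L^\infty L^2}+\n{\nabla\om}_{L^2L^2}\lesssim\ve$.

Let $0\le\xi(\tau)\le1$ be smooth, equal to $1$ on $[-T,T]$, and supported in $|\tau|<T+1$. Put $w=\xi\om^\sharp$ and $\vartheta=\int_0^\tau\alpha$, so that $d\vartheta\sim d\tau$. Then $\nu\pa_\vartheta w+Lw=g_1+g_2$ for all $\vartheta\in\R$, where
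\begin{align*}
g_1&=Q\big[\nu\alpha^{-1}\big(\xi\operatorname{sgn}(\tau)(\Delta+\beta)\om+\xi'\om\big)-\xi\operatorname{div}(u^\sharp\om)\big],\\
g_2&=-\xi\,Q(u^\flat\cdot\nabla\om).
\end{align*}
Let $M=\n w_{L^2H^{-1}}$. Ladyzhenskaya's inequality gives
\[
\xi\n{u^\sharp\om}\le\xi\n{u^\sharp}_{L^4}\n\om_{L^4}\lesssim\ve\n w_{H^{-1}}^{1/2}\n{\nabla\om}^{1/2},
\]
and Lemma \ref{lem:Linf} gives $\n{u^\flat}_{L^\infty}\lesssim\ve$. Therefore
\[
\n{g_1}_{L^2H^{-1}}\lesssim\nu\ve+\ve^{3/2}M^{1/2},\qquad\n{g_2}_{L^2L^2}\lesssim\ve^2 .
\]
Take the Fourier transform in $\vartheta$, apply \eqref{key} at each frequency, and use Plancherel's theorem. We obtain
\[
M\lesssim\ell^2\ve+\ell^{-2}\big(\nu\ve+\ve^{3/2}M^{1/2}\big)+\ell^{-1}\ve^2 .
\]
By Young's inequality, $M\lesssim\ve(\ell^2+\ell^{-2}\nu+\ell^{-4}\ve^2+\ell^{-1}\ve)$. The choice $\ell^2=\kappa$ gives $M\lesssim\kappa\ve$. The second bound follows from $\n w^2\lesssim\n w_{H^{-1}}\n w_{H^1}$.
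\end{proof}

\section{Metastability of the vortex}\label{sec:slow}

In this section $\ell=\ve^{1/3}$. Let $\V$ be the span of the real radial Dirichlet eigenfunctions of $\A_0$ with eigenvalue at most $\ell^{-2}$, and let $P_\V$ be the orthogonal projection onto it. For $\vp\in\V$, elliptic regularity and Agmon's inequality give $\n\vp_{H^2}\lesssim\ell^{-2}\n\vp$ and
\begin{equation}\label{bern}
\n\vp_{C^2}\lesssim\ell^{-2}\n\vp_{H^1},\qquad\n\vp_{C^3}\lesssim\ell^{-2}\n\vp_{H^2},\qquad\n\vp_{C^4}\lesssim\ell^{-3}\n\vp_{H^2}.
\end{equation}
These norms are taken in the variable $y$. For functions of time, put
\[
\n\vp_Y=\n\vp_{L^\infty H^1}+\n\vp_{L^2H^2}+\n{\pa_\tau\vp}_{L^2L^2}.
\]

\begin{lemma}\label{lem:cas}
If $\vp\in C^1([0,T];\V)$ and $\vp(T)=0$, then
\[
\Big|\int_0^T\lra{\om,-\pa_\tau\vp+\A\vp-\beta\vp}\,d\tau-\lra{\om^{\rm in},\vp(0)}\Big|\lesssim\ell\ve\,\n\vp_Y .
\]
\end{lemma}

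\begin{proof}
We have $\pa_s\om_*\ne0$ on $[0,1]$. For $\vp\in\V$, define $N_\vp$ on $\R$ by $N_\vp'(\om_*(s))=\vp(s)$ and $N_\vp(\om_*(1))=0$, extending $N_\vp''$ by constants outside the range of $\om_*$. This construction is linear in $\vp$.

Put $\Gamma=\pa_s\vp/\pa_s\om_*$. For real $v$ we have $N_\vp''(\om_*(s)+v)=\Gamma(s')$, with $s'\in[0,1]$ and $|s'-s|\lesssim|v|$. With $r=\sqrt s$, the identity $2\pa_s\vp=\int_0^1\pa_r^2\vp(tr)\,dt$ and the bound $|\pa_s\vp|\lesssim|\nabla^2\vp|$ give
\[
\n\Gamma\lesssim\n\vp_{H^2},\qquad|\Gamma|\lesssim\n\vp_{C^2},\qquad|\pa_r\Gamma|\lesssim\n\vp_{C^3},\qquad|\pa_s\Gamma|\lesssim\n\vp_{C^4}.
\]
Moreover $|\nabla\om_*|\lesssim\sqrt s$ and $\sqrt s\,|\sqrt s-\sqrt{s'}|\le|s-s'|$. By \eqref{bern},
\begin{align}
|N_\vp''|&\lesssim\ell^{-2}\n\vp_{H^1},\label{N1}\\
|N_\vp''(\om_*+v)|&\lesssim|\Gamma|+\ell^{-3}\n\vp_{H^2}|v|,\label{N2}\\
|\nabla\om_*|\,|N_\vp''(\om_*+v)-N_\vp''(\om_*)|&\lesssim\ell^{-2}\n\vp_{H^2}|v| .\label{N3}
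\end{align}

Define $\mathcal C$ and $\mathcal Q$ by
\[
\mathcal C(\vp,\om)=\int\big(N_\vp(\om_*+\om)-N_\vp(\om_*)\big)=\lra{\vp,\om}+\mathcal Q(\vp,\om).
\]
By \eqref{N1}, $|\mathcal Q(\vp,\om)|\lesssim\ell^{-2}\ve^2\n\vp_{H^1}$. By \eqref{N2}, the Gagliardo--Nirenberg inequality and $\ell^3=\ve$, we also have
\[
|\mathcal Q(\vp,\om)|\lesssim\n\vp_{H^2}\big(\n\om_{L^4}^2+\ell^{-3}\n\om_{L^3}^3\big)\lesssim\ell^{-2}\ve\n\vp\,\n{\nabla\om}.
\]

Now let $\vp$ depend on $\tau$. The term of order $\nu^{-1}$ in \eqref{NS} is the transport of $\om_*+\om$ by a divergence-free field tangent to $\pa D$. It does not change the Casimir, so
\[
\frac d{d\tau}\mathcal C(\vp,\om)=\mathcal C(\pa_\tau\vp,\om)+\int N_\vp'(\om_*+\om)\,(\Delta\om+\beta\om).
\]
On the boundary, $N_\vp'(\om_*+\om)=\vp=0$. Hence the last integral equals
\begin{multline*}
\lra{\om,-\A\vp+\beta\vp}-\int N_\vp''(\om_*+\om)|\nabla\om|^2+\beta\int\big(N_\vp'(\om_*+\om)-\vp\big)\om\\
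-\int\big(N_\vp''(\om_*+\om)-N_\vp''(\om_*)\big)\nabla\om_*\cdot\nabla\om .
\end{multline*}
By \eqref{N1} and \eqref{N3}, the last three terms are bounded by a multiple of
\[
\ell^{-2}\big(\n\vp_{H^1}\n{\nabla\om}^2+\ve\n\vp_{H^2}\n{\nabla\om}\big).
\]
We integrate in time, using the first bound on $\mathcal Q$ at $\tau=0$ and the second one for $\mathcal Q(\pa_\tau\vp,\om)$. By Lemma \ref{lem:en}, all errors are $O(\ell^{-2}\ve^2\n\vp_Y)$, and $\ell^{-2}\ve^2=\ell\ve$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Estimate \eqref{ID} is contained in Proposition \ref{prop:fast}. Let $m=P\om$ and $z=m-m^{\rm av}$, so that $\om-\om^{\rm av}=z+Sz+\om^\sharp$. Since $\n z_{L^2H^1}\lesssim\ve$,
\begin{equation}\label{high}
\n{(1-P_\V)z}_{L^2L^2}\lesssim\ell\ve .
\end{equation}
Let $\mathcal M=-\pa_\tau+\A_0+(R-\beta)^*$, and let $\vp(\tau)\in\V$ solve the linear ordinary differential equation
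\[
P_\V\mathcal M\vp=P_\V z,\qquad\vp(T)=0 .
\]
Testing it against $\A_0\vp$ gives $\n\vp_Y\lesssim\n{P_\V z}_{L^2L^2}$, uniformly in $\ell$.

By \eqref{AV2}, $\int_0^T\lra{m^{\rm av},\mathcal M\vp}\,d\tau=\lra{\om^{\rm in},\vp(0)}$. Since $\om=m+Sm+\om^\sharp$,
\[
\lra{\om,-\pa_\tau\vp+\A\vp-\beta\vp}=\lra{m,\mathcal M\vp}+\lra{\om^\sharp,\A\vp}.
\]
Thus Lemma \ref{lem:cas} and Proposition \ref{prop:fast} imply
\[
\Big|\int_0^T\lra{z,\mathcal M\vp}\,d\tau\Big|\lesssim(\ell+\kappa^{1/2})\,\ve\,\n\vp_Y .
\]
On the other hand, $\mathcal M\vp=P_\V z+(1-P_\V)(R-\beta)^*\vp$. Together with \eqref{high} and $\ell\le\kappa^{1/2}$, this gives $\n z_{L^2L^2}\lesssim\kappa^{1/2}\ve$, and \eqref{ED} follows.

If $P\om^{\rm in}=0$, then $\om^{\rm av}=0$. By Lemma \ref{lem:en},
\[
\tau\n{\om(\tau)}^2\lesssim\int_0^\tau\n{\om(\tau')}^2d\tau'\lesssim\kappa\ve^2,
\]
which is \eqref{PT}.
\end{proof}

\section{Coercive estimates and examples}\label{sec:ex}

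The following lemma uses the substitution of \cite[Lemma 2.1]{CLSZ}, with the classical translation mode of a radial vortex as ground state.

\begin{lemma}\label{lem:rad}
A radial vortex in the unit disk with $f\neq0$ on $\overline D$ satisfies {\rm(H1)} and has no even neutral mode.
\end{lemma}

\begin{proof}
In this proof, primes denote derivatives in $r$. We have $\om_*=2\Omega+r\Omega'$ and $\om_*'=-fr\Omega$. Hence $r^3\Omega'=-\int_0^rf\Omega\,t^3dt$, which gives (H1).

Let $\Delta_k=\pa_r^2+r^{-1}\pa_r-k^2r^{-2}$ and $c=\la/k$. For $k\ne0$, the $k$-th component of a neutral mode solves
\[
-(\Omega-c)\Delta_k\psi_k=f\Omega\psi_k .
\]
As $\om_k$ is locally square integrable, $\psi_k$ is $C^1$ on $(0,1]$ and vanishes wherever $\Omega=c$ in $(0,1]$. The function $H=r(\Omega-c)$ solves the same equation with $k=1$.

Divide by $\Omega-c$, and test against $\bar\psi_k$ on a component $J$ of $\{r\in(0,1):\Omega\ne c\}$. This gives
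\[
\int_J\Big(H^2\Big|\Big(\frac{\psi_k}H\Big)'\Big|^2+\frac{k^2-1}{r^2}|\psi_k|^2\Big)r\,dr=0 .
\]
Indeed, the boundary term $r\bar\psi_k\psi_k'-r|\psi_k|^2H'/H$ vanishes at a positive endpoint because $\psi_k$ does. It vanishes along a sequence $r\to0$ because $\psi\in H^1$. Therefore $\psi_k=0$ for $|k|\ge2$. An even neutral mode has no other component.
\end{proof}

For $k=1$ and $c=\Omega|_{r=1}$, the function $He^{i\theta}$ is the stream function of a neutral mode. This is why Theorem \ref{thm:ex}(a) concerns even perturbations.

\begin{proof}[\bf Proof of Theorem \ref{thm:ex}]
It suffices to verify (H1), (H2) and \eqref{key}.

(a) Condition (H2) holds by definition. The first eigenvalue is simple, so the normalized eigenfunction is even and depends smoothly on $\delta$. For $\delta=0$ it is a radial vortex with $f=\mu$, and Lemma \ref{lem:rad} applies. For small $\delta$ it is still a vortex, and the triple $(a,\Omega,f)$ depends continuously on $\delta$ in $C^2$ by Lemma \ref{lem:AA}. So (H1) persists, and Proposition \ref{prop:key} gives \eqref{key}. Multiplying $\psi_*$ by a positive constant only rescales $L$.

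(b) Let $\mathcal H=\frac14r^2-\frac16r^3\cos3\theta$. Then $\Delta\mathcal H=1$, and the critical points of $\mathcal H$ are the origin and three saddles at the level $\frac1{12}$. Thus $h-\mathcal H$ is the vortex corresponding to $\delta=0$.

The streamline $\{\mathcal H=e\}$ is given by $r=2\sqrt e\,(1-\frac23r\cos3\theta)^{-1/2}$. By Lagrange inversion,
\[
r^2=\sum_{n\ge2}c_n\,e^{n/2}\cos^{n-2}3\theta,\qquad c_n>0 .
\]
Pringsheim's theorem, applied at $\theta=0$, shows that the series converges for $e<\frac1{12}$. The enclosed area is therefore $\sum_{j\ge1}A_je^j$, with all $A_j>0$. The period is the derivative of the area in $e$, so $\Omega'<0$ on $[0,1]$.

For $\delta=0$ we have $f=0$, and the triple is admissible. It has no neutral mode, since $(\Omega-\la/k)\om_k=0$ forces $\om_k=0$. For small $\delta>0$, the vortex $\psi_*=(-\Delta-\delta)^{-1}1$ satisfies (H1) and $0<f=\delta<\mu$. Proposition \ref{prop:key} gives \eqref{key}.
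\end{proof}

\appendix

\section{Action-angle coordinates}
The next statement is classical; compare \cite{CV}. We recall the construction to make the dependence on parameters clear.

\begin{lemma}\label{lem:AA}
For each vortex there is a smooth diffeomorphism $\Phi$ from the closed unit disk onto $\overline D$, with constant positive Jacobian, such that $\psi_*\circ\Phi$ is a smooth function of $|y|^2$ with negative derivative. For a smooth family of vortices, $\Phi$ can locally be chosen smooth in the parameter.
\end{lemma}

\begin{proof}
The Morse lemma, followed by the flow of a field transverse to the level sets, gives a map with all these properties except that its Jacobian $J>0$ need not be constant. Let $J_t=(1-t)J+tPJ$ and
\[
v_t=\frac1{2\pi J_t}\int_0^{2\pi}\theta'\,(J-PJ)(r,\theta+\theta')\,d\theta' .
\]
The vector field $v_t\pa_\theta$ is smooth on the disk, and $\pa_tJ_t+\pa_\theta(J_tv_t)=0$. Its flow preserves circles and carries $J$ to $PJ$. A smooth change of the variable $|y|^2$ then makes the Jacobian constant. Each step is smooth in parameters.
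\end{proof}

\section{A velocity estimate for the slow part}

\begin{lemma}\label{lem:Linf}
We have $\n{u^\flat}_{L^\infty}\lesssim\n{P\om}$.
\end{lemma}

\begin{proof}
Let $m=P\om$. Since $Sm\in H^2$, it suffices to bound the velocity $\int K(x,x')m(x')\,dx'$. The Biot--Savart kernel of $D$ satisfies $|K|\lesssim|x-x'|^{-1}$ and $|\nabla_xK|\lesssim|x-x'|^{-2}$. Write $x=\Phi(y)$, $x'=\Phi(y')$, $r=|y|$ and $r'=|y'|$.

For $r'\le2r$ we have
\[
\int_0^{2\pi}\frac{d\theta'}{|y-y'|}\lesssim\frac1r\log\Big(2+\frac r{|r-r'|}\Big).
\]
Since $m$ is radial, this region contributes $O(\n m)$ by the Cauchy--Schwarz inequality.

For $r'>2r$ we have $K(x,x')=K(x_0,x')+O(r/r'^2)$, and $K(x_0,\Phi(y'))$ is an odd function of $y'$ plus a bounded one. The odd part integrates to zero against $m$. The remaining kernels are bounded in $L^2(\{r'>2r\})$, uniformly in $r$.
\end{proof}

\section{Optimality of the linear rate}\label{app:opt}
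We show that $\nu^{1/2}$ cannot be replaced by $o(\nu^{1/2})$ in \eqref{ED}. Letting $\ve\to0$ with $\nu$ fixed, it is enough to consider the linearization of \eqref{NS}. Its propagator is bounded on $L^2$ uniformly in $\nu$, by Lemma \ref{lem:en}.

Let $\vp\ne0$ be smooth and compactly supported in the unit disk, with angular dependence $e^{2i\theta}$. Put $\ell=\nu^{1/4}$ and $\om_1=\ell\Delta_y[\vp(y/\ell)]$. Then $\om_1$ is even, $P\om_1=0$ and $\n{\om_1}\sim1$.

By duality and $H^2$ regularity, $\psi_1=\A^{-1}\om_1$ satisfies $\n{\psi_1}\lesssim\ell^2$. Testing $\A\psi_1=\om_1$ against $|y|^2\bar\psi_1$ gives $\n{|y|\nabla\psi_1}\lesssim\ell^2$. Hence
\[
\n{(L-2i\Omega(0))\om_1}\lesssim\ell^2,\qquad\n{\A\om_1}\lesssim\ell^{-2}.
\]
So $\operatorname{Re}\big[\exp\big(-2i\Omega(0)\nu^{-1}\int_0^\tau\alpha\big)\om_1\big]$ has constant norm and solves the linear equation up to an error $O(\nu^{-1/2})$ in $L^2$. By Duhamel's formula, the solution with data $\operatorname{Re}\om_1$ has norm $\gtrsim1$ for $\tau\le c\nu^{1/2}$, whereas $\om^{\rm av}=0$.

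\end{document}
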